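\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}

\title{Nearly quadratically many distinct distances\\ on almost every algebraic curve of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on almost every real plane curve of degree $d$, every set of $n$ points determines at least $c_dn^{2-O(1/d^2)}$ distinct distances. Likewise, almost every real polynomial $f$ of degree $d$ satisfies $|f(A,B)|\ge c_dn^{2-O(1/d^2)}$ for all $n$-element sets $A,B\subset\R$. For every $d\ge3$ our exponents exceed the previous best exponent $3/2$. Thus Elekes's near-quadratic conjecture, which is false in general, holds for generic polynomials in the limit of large degree. The proof uses derivations of the field $\C$ to lift a planar incidence problem to a space of high dimension.
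\end{abstract}

\section{Introduction}

\subsection*{Previous results}
Pach and de Zeeuw \cite{PZ} proved that $n$ points on a plane algebraic curve containing no line or circle determine $\Omega(n^{4/3})$ distinct distances. They also proved a version for two curves. This improved a bound of Charalambides \cite{Cha} and extended the result of Sharir, Sheffer and Solymosi \cite{SSS} for two lines.

These questions belong to the Elekes--R\'onyai problem \cite{ER}: how small can $f(A,B)=\{f(a,b):a\in A,\ b\in B\}$ be when $|A|=|B|=n$? For real polynomials not of the special forms $g(u(x)+v(y))$ and $g(u(x)v(y))$, Raz, Sharir and Solymosi \cite{RSS} proved $|f(A,B)|=\Omega(n^{4/3})$. The best known bound is $\Omega(n^{3/2})$, due to Solymosi and Zahl \cite{SZ}. It comes from their real Elekes--Szab\'o theorem, which also applies to distance problems of the above kind.

Elekes conjectured that the truth is $n^{2-o(1)}$. Pohoata \cite{Po} recently disproved this: for $f=x+y+(x-y)^2$ there are arbitrarily large sets with $|f(A,A)|\le|A|^{2-c}$. This leaves open whether any polynomial or curve comes close to the conjecture. To our knowledge, no exponent above $3/2$ was known for even one real polynomial or one algebraic curve.

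\subsection*{New results}
Call a real polynomial of degree $d$ in two variables \emph{generic} if its $\binom{d+2}2$ coefficients are algebraically independent over $\Q$, and call its zero set a \emph{generic curve}. Lebesgue-almost every polynomial is generic. By the Lindemann--Weierstrass theorem, the coefficients $e^{\sqrt2},e^{\sqrt3},e^{\sqrt5},e^{\sqrt7},\dots$ give an explicit example. The finite sets in all our theorems are arbitrary, and may depend on the curve or polynomial.

\begin{theorem}\label{thm:curves}
Let $Z\subset\R^2$ be a generic curve of degree $d\ge3$. For any $n$-point sets $A,B\subset Z$, the number of distinct distances between $A$ and $B$ is at least
\[
c_d\,n^{\,2-\frac4{d^2-3d+10}},
\]
where $c_d>0$ depends only on $d$. The same holds if $B$ lies on a second curve of degree at most $d$, and the coefficients of the two curves are jointly algebraically independent.
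\end{theorem}

For $d=3,4,5,10$ the exponent is $8/5$, $12/7$, $9/5$, $39/20$.

\begin{theorem}\label{thm:poly}
Let $f\in\R[x,y]$ be generic of degree $d\ge3$. For all $n$-element sets $A,B\subset\R$,
\[
|f(A,B)|\ge c_d\,n^{\,2-\frac4{d^2-d+6}}.
\]
\end{theorem}

Some hypothesis beyond large degree is needed here, since the powers of Pohoata's polynomial are not special and keep his fixed power saving.

Both theorems follow from a criterion that applies to individual functions. Let $Z_1,Z_2$ be irreducible complex affine curves defined over $\R$, in any ambient dimension, and let $f$ be a real polynomial function on $Z_1\times Z_2$. Consider the smooth complex points $z$ of $Z_1\times Z_2$ at which $df=0$ and $f_{xx}f_{yy}\ne0$, where $x,y$ are local coordinates on $Z_1,Z_2$. At such a point the number
\[
\lambda(z)=\frac{f_{xy}(z)^2}{f_{xx}(z)f_{yy}(z)}
\]
does not depend on the coordinates. For the squared distance between two lines at angle $\theta$, it is $\cos^2\theta$. Let $\tau(f)$ be the transcendence degree over $\Q$ of the field generated by all the $\lambda(z)$.

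\begin{theorem}\label{thm:main}
Let $1\le\tau\le\tau(f)$. If $A\subset Z_1(\R)$ and $B\subset Z_2(\R)$ have $n$ points each and $S\subset\R$ is finite, then
\[
\#\{(a,b)\in A\times B:f(a,b)\in S\}\lesssim\bigl(n^2|S|\bigr)^{\frac{\tau+3}{2\tau+5}}.
\]
In particular $|f(A,B)|\gtrsim n^{2-2/(\tau+3)}$.
\end{theorem}

Implied constants never depend on the finite sets. When $|S|=n$ the first bound is $O(n^{3/2+3/(4\tau+10)})$, which for $\tau\ge2$ improves the Elekes--Szab\'o bound $O(n^{12/7})$ of \cite{SZ}.

The method also applies to the analogue of the unit distance problem for a generic curve. For translates of a curve the standard bound is $O(n^{4/3})$. It is sharp for some curves \cite{SSz}, and a power saving for circles was obtained recently in \cite{OAI}.

\begin{theorem}\label{thm:translates}
Let $Z$ be a generic curve of degree $d\ge3$. Then $n$ points and $n$ translates of $Z$ have $O\bigl(n^{1+2/(d^2+3d-8)}\bigr)$ incidences. For cubics this is $O(n^{6/5})$.
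\end{theorem}

We do not obtain $n^{2-o(1)}$ distances on a fixed curve. The method says nothing about curves or polynomials with algebraic coefficients, and for two lines it at best recovers the exponent $3/2$.

\subsection*{The idea, and credit}
A small image forces many solutions of $f(a,b)=f(a',b')$. These solutions lie on a threefold $X$ with two families of curves, obtained by fixing $(a,a')$ or $(b,b')$. Apply a derivation $\delta$ of the field $\C$ to the equation. The result shows that the highly discontinuous function
\[
f_x(a,b)\,\delta a-f_x(a',b')\,\delta a'
\]
is algebraic of bounded degree along every curve of \emph{both} families. So $\tau$ derivations lift the whole configuration to dimension $\tau+3$. If there are too many solutions, the polynomial method traps the lift in a proper subvariety. We show that this forces a relation among the derivations, and that the numbers $\lambda(z)$ obstruct any such relation.

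The reduction to quadruples follows \cite{SSS,PZ}, and the restriction to nearby quadruples is the proximity idea of \cite{SZ}. The use of a contact form is inspired by \cite{ESZ}. Lemma~\ref{lem:closure} is in the spirit of \cite{GK,Wa}. Derivations of the ground field are a classical tool in Diophantine geometry (see \cite{Bu}), and Step~5 of Section~\ref{sec:lift} is an argument of Ostrowski--Kolchin type \cite{Ko}. That genericity can force few repeated distances was shown for the infinite-dimensional space of all norms in \cite{Ma,ABS}. Here only a fixed finite number of parameters is generic.

\section{A lemma on finite sets}

For $V\subset\C^N$, let $I_t(V)$ be the space of polynomials of degree at most $t$ that vanish on $V$. Let $H_V(t)$ be its codimension among all polynomials of degree at most $t$. We use three facts.

\begin{itemize}
\item[(H1)] $H_V(\kappa t)\le\kappa^NH_V(t)$ for positive integers $\kappa,t$. Indeed, $H_V(t)$ counts the standard monomials of degree at most $t$ for a graded monomial order. Standard monomials are closed under division, and the map $\gamma\mapsto\lfloor\gamma/\kappa\rfloor$ on exponent vectors is at most $\kappa^N$-to-one.
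\item[(H2)] (Chardin \cite{Ch}.) If $V$ is an algebraic set of pure dimension $i$, then $H_V(t)\le\deg V\binom{t+i}i$.
\item[(H3)] (Chardin--Philippon \cite[Corollaire 3]{CP}; see also \cite{Mar}.) Suppose moreover that $V$ is a union of irreducible components of the common zero set of some polynomials of degree at most $s$. Put $t_0=(N-i)(s-1)$. Then $H_V(t)\ge\deg V\binom{t-t_0+i}i$ for $t>t_0$.
\end{itemize}

Let $F=(F_1,\dots,F_c)$ be polynomials of degree at most $D$, and let $J$ be a $c\times c$ minor of their Jacobian matrix, with $J=1$ if $c=0$. Let $z_1,\dots,z_m$ be the $m=N-c$ coordinates not used in $J$. Define $\xi_lQ$ to be the Jacobian determinant of $(F,Q)$ with respect to the coordinates used in $J$ together with $z_l$. Then $\xi_l$ is a vector field whose coefficients have degree at most $ND$. Where $J\ne0$, the set $\{F=0\}$ is a manifold with local coordinates $z_1,\dots,z_m$, and $\xi_l$ restricts to $\pm J\,\partial/\partial z_l$ on it.

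\begin{lemma}\label{lem:closure}
For all positive integers $N,C$ there is $C'$ with the following property. Let $E\subset\C^N$ be finite and nonempty, and let $D_0$ be a positive integer. Then there are $D\in[D_0,C'D_0]$, polynomials $F_1,\dots,F_c\in I_D(E)$, and a minor $J$ as above, not identically zero on $E$, such that the following holds.

If $\deg R\le CD$ and $JR$ is not identically zero on $E$, then there is $e\in E$ with $J(e)R(e)\ne0$ such that every member of $I_{CD}(E)$ vanishes on $\{F=0\}$ near $e$.
\end{lemma}

\begin{proof}
Let $\mu$ be a large integer depending only on $N$, and put $M=2\mu C+N+C+\mu N$. Let $c(t)$ be the maximum over $e\in E$ of $\dim\{dQ(e):Q\in I_t(E)\}$. This is nondecreasing in $t$ and lies between $0$ and $N$. Hence $c(D)=c(MD)=:c$ for some $D=M^iD_0$ with $0\le i\le N$. Choose $F_1,\dots,F_c\in I_D(E)$ and a minor $J$ that is nonzero at some point of $E$. Since $c(MD)=c$,
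\begin{equation}\label{eq:xi}
\xi_lI_t(E)\subset I_{t+ND}(E)\qquad(t\le MD).
\end{equation}

Given $R$, put $E'=\{e\in E:J(e)R(e)\ne0\}$ and $s=CD$. If $m=0$ the conclusion is trivial, so assume $m\ge1$. We compare two estimates for $H_{E'}(2\mu s)$.

Let $Q\in I_{2\mu s}(E')$. Then $JRQ$ vanishes on $E$, and \eqref{eq:xi} can be applied to it $\mu$ times. So the restriction of $Q$ to $\{F=0\}$ vanishes to order at least $\mu$ at each point of $E'$.

Choose $E''\subset E'$ of size $H_{E'}(s)$, and polynomials $L_e$ ($e\in E''$) of degree at most $s$ with $L_e(e)=1$ and $L_e=0$ on the rest of $E''$. Suppose that
\[
\sum_{e\in E''}L_e^\mu\,P_e(z_1,\dots,z_m),\qquad\deg P_e<\mu,
\]
vanishes on $E'$. Its degree is at most $2\mu s$, so on $\{F=0\}$ it vanishes to order $\mu$ at each $e\in E''$. So do all its terms other than the one indexed by $e$. Hence $P_e=0$ for every $e$, and
\begin{equation}\label{eq:lower}
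H_{E'}(2\mu s)\ge\binom{\mu-1+m}mH_{E'}(s)\ge\frac{\mu^m}{m!}H_{E'}(s).
\end{equation}

Now suppose the conclusion fails at every $e\in E'$. Then the zero set of $I_s(E')$ has local dimension at most $m-1$ at each point of $E'$. Let $V_i$ be the union of its $i$-dimensional components, so that $E'\subset V_0\cup\dots\cup V_{m-1}$. By (H3) and (H1),
\[
\deg V_i\binom{s+i}i\le H_{V_i}((N+1)s)\le(N+1)^NH_{V_i}(s)\le(N+1)^NH_{E'}(s).
\]
Therefore (H2) gives
\[
H_{E'}(2\mu s)\le\sum_{i<m}\deg V_i\binom{2\mu s+i}i\le N(N+1)^N(2\mu)^{m-1}H_{E'}(s).
\]
This contradicts \eqref{eq:lower} when $\mu$ is large in terms of $N$.
\end{proof}

\section{The lifting theorem}\label{sec:lift}

A \emph{derivation} of $\C$ is an additive map $\delta:\C\to\C$ with $\delta(uv)=u\,\delta v+v\,\delta u$.

Let $X$ be an irreducible complex threefold with function field $K$. Suppose we are given $x,x',y,y'\in K$, nonzero $p,p',q,q'\in K$, derivations $\delta_1,\dots,\delta_\tau$ of $\C$, and $G_1,\dots,G_\tau\in K$, where $\tau\ge1$. Assume that on a dense Zariski-open subset of $X$,
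\begin{align}
p\,dx-p'\,dx'+q\,dy-q'\,dy'&=0,\label{eq:form}\\
p\,\delta_ix-p'\,\delta_ix'+q\,\delta_iy-q'\,\delta_iy'&=G_i\qquad(1\le i\le\tau).\label{eq:der}
\end{align}
Equation \eqref{eq:der} is meant pointwise: at a point $e$, the symbol $\delta_ix$ denotes $\delta_i$ applied to the complex number $x(e)$.

Let $M_1$ and $M_2$ be the algebraic closures in $K$ of $\C(x,x')$ and $\C(y,y')$. Put
\[
K_1=M_1(p'/p),\qquad K_2=M_2(q'/q),\qquad K_0=K_1\cap K_2.
\]

\begin{theorem}\label{thm:lift}
Assume the following.
\begin{itemize}
\item[\textup{(A)}] $M_1\ne M_2$, and each of the triples $(x,x',p'/p)$ and $(y,y',q'/q)$ is algebraically independent over $\C$.
\item[\textup{(B)}] No nontrivial $K_0$-linear combination of $G_1,\dots,G_\tau$ lies in $pK_1+qK_2$.
\end{itemize}
Then there is a dense Zariski-open set $X^\circ\subset X$ with the following property. If $E\subset X^\circ$ is finite, and each of the maps $(x,x')$ and $(y,y')$ takes at most $r$ values on $E$, then
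\[
|E|\lesssim r^{\frac{\tau+3}{\tau+2}}.
\]
\end{theorem}

\begin{proof}
For $j=1,2$ choose dominant morphisms of affine varieties $U_j\to T_j\to S_j$ realizing $K\supset K_j\supset M_j$, with $U_j$ open in $X$. By (A), the extension $K/K_j$ is finite. Also $M_j$ is algebraically closed in $K$. So after shrinking we may assume:
\begin{itemize}
\item the nonempty fibres of $U_j\to S_j$ are irreducible curves, which we call \emph{$j$-fibres};
\item $U_j\to T_j$ is finite \'etale, and $\cO(U_j)$ is a free $\cO(T_j)$-module;
\item $(x,x')$ and $(y,y')$ are quasi-finite morphisms on $S_1$ and $S_2$ respectively, $p'/p\in\cO(T_1)$, and $q'/q\in\cO(T_2)$.
\end{itemize}
The form $\alpha=p\,dx-p'\,dx'$ vanishes on the fibres of both types, by \eqref{eq:form}. By (A), $\alpha\wedge d\alpha\ne0$.

Choose a smooth nonempty $X^\circ$ that is a principal open subset of both $U_1$ and $U_2$. Take it so small that on it all the given functions are regular, \eqref{eq:form} and \eqref{eq:der} hold, $p$, $q$ and $\alpha\wedge d\alpha$ vanish nowhere, and the two fibres through each point are smooth with distinct tangents. These two tangents then span $\ker\alpha$, and $d\alpha$ is nonzero on their span.

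A nonempty set $E$ as in the theorem meets $O(r)$ fibres. Put $k=c|E|/r$ with $c>0$ small. Repeatedly delete the points on any fibre that has fewer than $k$ remaining points. A nonempty set survives. So it suffices to prove:
\begin{equation}\label{eq:goal}
\text{if every fibre meeting $E\ne\emptyset$ contains at least $k$ points of $E$, then }k\lesssim|E|^{1/(\tau+3)}.
\end{equation}

\medskip\noindent\textbf{Step 1: the lift.}
Let $\widetilde X=X^\circ\times\C^\tau$, with coordinates $\nu=(\nu_1,\dots,\nu_\tau)$ on the second factor. Fix a closed embedding $\widetilde X\subset\C^N$. Lift each point of $X^\circ$ to $\widetilde X$ by setting $\nu_i=p\,\delta_ix-p'\,\delta_ix'$. By \eqref{eq:der}, the lift is described by either of the systems
\begin{equation}\label{eq:lift}
\frac{\nu_i}p=\delta_ix-\frac{p'}p\,\delta_ix',
\qquad\qquad
\frac{\nu_i-G_i}q=-\delta_iy+\frac{q'}q\,\delta_iy'.
\end{equation}
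The numbers $\delta_ix,\delta_ix'$ are constant along a $1$-fibre, and $\delta_iy,\delta_iy'$ are constant along a $2$-fibre. Hence every fibre in $X^\circ$ lifts to an irreducible algebraic curve in $\C^N$ of degree $O(1)$. Let $\widetilde E$ be the lift of $E$.

\medskip\noindent\textbf{Step 2: descent of equations.}
Put $\mathcal B=\cO(T_1)[\nu/p]$ and $\mathcal A=\cO(U_1)[\nu/p]$. Then $\mathcal A=\bigoplus_l\beta_l\mathcal B$ for a basis $(\beta_l)$ of $\cO(U_1)$ over $\cO(T_1)$, and the map
\[
\Phi:\operatorname{Spec}\mathcal A\to\operatorname{Spec}\mathcal B
\]
is finite \'etale. Moreover $\cO(\widetilde X)=\mathcal A[1/h]$ for some $h\in\cO(U_1)$. Replacing $h$ by a power, we may assume that $hz\in\mathcal A$ for each coordinate $z$ of $\C^N$. Multiplication by $h$ and by each $hz$ is given by a fixed matrix over $\mathcal B$. It follows that for any polynomial $Q$ of degree at most $t$, where $t\ge1$,
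\begin{equation}\label{eq:descent}
h^tQ=\sum_l\beta_lQ_l\quad\text{on }\widetilde X,
\end{equation}
where each $Q_l\in\mathcal B$ is represented by a polynomial of degree at most $C_0t$. The constant $C_0$ does not depend on $Q$ or $t$.

The first system in \eqref{eq:lift} extends a lifted $1$-fibre to an irreducible curve $\gamma\subset\operatorname{Spec}\mathcal A$. Its equations lie in $\mathcal B$, so $\gamma=\Phi^{-1}(\Phi(\gamma))$. The $\beta_l$ restrict to a basis of the functions on each fibre of $\Phi$. Consequently, \emph{if $Q$ vanishes on a lifted $1$-fibre, then so does every $Q_l$.}

The same statements hold for $2$-fibres, with $(\nu-G)/q$ in place of $\nu/p$.

\medskip\noindent\textbf{Step 3: a proper subvariety that dominates $X$.}
Pull $\alpha$ back to $\widetilde X$ and extend it to a polynomial $1$-form on $\C^N$. Since $\dim\widetilde X=\tau+3$, there is $D_0\lesssim|E|^{1/(\tau+3)}$ such that $I_{D_0}(\widetilde E)$ contains defining equations for $\widetilde X$, and also a polynomial that is not identically zero on $\widetilde X$. Apply Lemma~\ref{lem:closure} to $\widetilde E$ with a constant $C\ge\max(C_0,\,2N+\deg\alpha)$. We obtain $D\lesssim D_0$, $F$ and $J$.

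Suppose for a contradiction that $k/D$ exceeds the degree bound for lifted fibres. By B\'ezout's inequality, $F$ then vanishes on the lift of every fibre that meets $E$.

We claim that some $J\alpha(\xi_l)$ is not identically zero on $\widetilde E$. Otherwise all these polynomials lie in $I_{CD}(\widetilde E)$. The lemma with $R=1$ then gives a point of $\widetilde E$ near which $\alpha$ restricts to zero on the manifold $\{F=0\}$. So does $d\alpha$. This is impossible, because the manifold contains both lifted fibres through the point.

Apply the lemma with $R=\alpha(\xi_l)$ for such an $l$. Let $e\in\widetilde E$ be the resulting point, and let $W$ be the unique irreducible component of $\{F=0\}$ through $e$. Every member of $I_{CD}(\widetilde E)$ vanishes on $W$, so $W\subsetneq\widetilde X$. Also $W$ contains both lifted fibres through $e$. The projection of $T_eW$ to the tangent space of $X$ therefore contains $\ker\alpha$, and it contains a vector outside $\ker\alpha$ because $R(e)\ne0$. Hence $W$ dominates $X$. The ideal of $W$ thus generates a nonzero proper ideal $\mathfrak p\subset K[\nu]$.

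\medskip\noindent\textbf{Step 4: $W$ descends on both sides.}
Apply \eqref{eq:descent} to $F_1,\dots,F_c$. The resulting elements of $\mathcal B$ vanish on $\widetilde E$ and have degree at most $CD$, so they vanish on $W$. Their common zero set in $\widetilde X$ lies in $\{F=0\}$. Let $\overline W$ be the closure of $W$ in $\operatorname{Spec}\mathcal A$. It follows that $\Phi^{-1}(\Phi(\overline W))$ coincides with $\overline W$ near $e$.

Let $\gamma\subset\overline W$ be the lifted $1$-fibre through $e$, and let $W'$ be any irreducible component of $\Phi^{-1}(\Phi(\overline W))$. Since $\Phi$ is finite and flat, $W'$ maps onto $\Phi(\overline W)$. So $W'$ contains infinitely many points of $\Phi^{-1}(\Phi(\gamma))=\gamma$. As $\gamma$ is irreducible, $e\in W'$, and therefore $W'=\overline W$.

Thus $\overline W=\Phi^{-1}(\Phi(\overline W))$. This also holds for the ideals, since $\Phi$ is \'etale. We conclude that $\mathfrak p$ is generated by elements of $K_1[\nu/p]$. In the same way, it is generated by elements of $K_2[(\nu-G)/q]$.

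\medskip\noindent\textbf{Step 5: a linear relation.}
Fix a graded monomial order on $K[\nu]$. Let $Q$ be the monic element of $\mathfrak p$ with the least leading monomial. It is unique, and its degree $m$ is at least $1$.

Write $Q$ in the variables $\nu/p$ and expand its coefficients in a basis of $K/K_1$. By Step~4 each component lies in $\mathfrak p$, so by minimality each is a scalar multiple of $Q$. Hence $p^{-m}Q\in K_1[\nu/p]$. Translating and rescaling the variables preserves leading monomials, so likewise $q^{-m}Q\in K_2[(\nu-G)/q]$.

Let $Q^{[m]}$ and $Q^{[m-1]}$ be the top two homogeneous parts of $Q$. The last two inclusions give
\[
Q^{[m]}\in K_0[\nu],\qquad Q^{[m-1]}\in pK_1[\nu],\qquad
Q^{[m-1]}+\sum_iG_i\frac{\partial Q^{[m]}}{\partial\nu_i}\in qK_2[\nu].
\]
Take the coefficient of a monomial that occurs in some $\partial Q^{[m]}/\partial\nu_i$. We obtain a nontrivial $K_0$-linear combination of the $G_i$ in $pK_1+qK_2$, contrary to (B). So $k\lesssim D$, which proves \eqref{eq:goal}.
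\end{proof}

\section{Critical points obstruct the relation}\label{sec:crit}

Let $f$ and $\tau$ be as in Theorem~\ref{thm:main}. Choose critical points $z_1,\dots,z_\tau$ whose invariants $\lambda(z_l)$ are algebraically independent. Extending these numbers to a transcendence basis of $\C/\Q$, we obtain derivations $\delta_i$ with $\delta_i\lambda(z_i)=1$ and $\delta_i\lambda(z_l)=0$ for $l\ne i$.

Choose linear forms $x$ on $Z_1$ and $y$ on $Z_2$, with rational coefficients, that are local coordinates at all the $z_l$. Delete finitely many points from each curve, keeping the $z_l$, so that $Y=Z_1\times Z_2$ is smooth and $(x,y):Y\to\C^2$ is \'etale. Then $\delta_i$ extends uniquely to a derivation $\hat\delta_i$ of $\cO(Y)$ that kills $x$ and $y$. It commutes with $\partial_x$ and $\partial_y$. For $h\in\cO(Y)$ and $z\in Y$ we have the chain rule
\begin{equation}\label{eq:chain}
\delta_i(h(z))=(\hat\delta_ih)(z)+h_x(z)\,\delta_i(x(z))+h_y(z)\,\delta_i(y(z)).
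\end{equation}
Indeed, $h\mapsto\delta_i(h(z))-(\hat\delta_ih)(z)$ is a $\C$-linear point derivation, so it is determined by its values on $x$ and $y$.

Put $p=f_x$, $q=f_y$ and $g_i=\hat\delta_if$. The set $\{(z,z')\in Y\times Y:f(z)=f(z')\}$ is smooth wherever $df(z)\ne0$. Let $X$ be its unique irreducible component containing the diagonal. In this section a prime denotes evaluation at $z'$. Then \eqref{eq:form} and \eqref{eq:der} hold with $G_i=g_i'-g_i$.

\begin{proposition}\label{prop:AB}
These data satisfy \textup{(A)} and \textup{(B)}.
\end{proposition}

\begin{proof}
Let $L=\C(Y)$ and $L_j=\C(Z_j)$. Write $\phi=\log(p/q)$. We use only its derivatives
\[
\phi_x=\frac{p_x}p-\frac{q_x}q,\qquad\phi_y=\frac{p_y}p-\frac{q_y}q.
\]
Put $\cF_1=L_1(\phi_x)$ and $\cF_2=L_2(\phi_y)$.

Since $\lambda(z_l)\ne0,1$, the curves $p=0$ and $q=0$ are smooth and transverse at $z_l$, and neither is tangent to a coordinate direction. Along each of these two branches, $\phi_x$ and $\phi_y$ have simple poles, while nonzero elements of $L_1$ and $L_2$ have order zero. So $\phi_x$ is transcendental over $L_1$, and $\phi_y$ is transcendental over $L_2$.

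For $R\in\cF_1^\times$, let $\deg R$ be the degree in $\phi_x$ of its numerator minus that of its denominator. Then $R$ has order $-\deg R$ along both branches, at every $z_l$. The analogous statement holds for $\cF_2$. Since $p/q$ has orders $1$ and $-1$ along the two branches,
\begin{equation}\label{eq:power}
(p/q)^m\in\cF_1^\times\cF_2^\times\quad\Longrightarrow\quad m=0.
\end{equation}

\medskip\noindent\textbf{Expansion along the diagonal.}
At a general point of the diagonal, $x$, $y$ and $t=(x'-x)/q$ are local coordinates on $X$. For $h\in L$ we have
\[
h'=h+t\,(qh_x-ph_y)+O(t^2).
\]
In particular $x,x'$ are algebraically independent, and so are $y,y'$. Also $M_1\ne M_2$, since together they generate $K$.

The order in $t$ is a valuation on $K$ with residue field $L$. The residue field of $M_1$ contains $L_1$ and is algebraic over $\C(x)$. It equals $L_1$, because $L_1$ is algebraically closed in $L$. Now $K_1$ is generated over $M_1$ by $(p'/p-1)/(x'-x)$, whose residue is
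\[
\frac{qp_x-pp_y}{pq}=\phi_x.
\]
This residue is transcendental over $L_1$. Hence $p'/p$ is transcendental over $M_1$, and the residue field of $K_1$ is $\cF_1$. The symmetric statements hold for $K_2$, so (A) is proved.

The elements $x'-x=qt$ and $y'-y=-pt+O(t^2)$ are uniformizers of $K_1$ and $K_2$. So the leading terms of nonzero elements of $K_1$ and $K_2$ have the respective forms
\begin{equation}\label{eq:lead}
R_1q^mt^m\quad(R_1\in\cF_1^\times),\qquad R_2p^mt^m\quad(R_2\in\cF_2^\times).
\end{equation}
By \eqref{eq:power}, every nonzero element of $K_0$ has order zero, and its residue lies in $\cF_1\cap\cF_2$.

Suppose that (B) fails, so that a nontrivial $K_0$-combination of the $G_i$ equals $ph_1+qh_2$ with $h_j\in K_j$. This combination has order at least $1$. If $h_1$ or $h_2$ had order $m<1$, their leading terms would cancel. Then \eqref{eq:lead} would give $(p/q)^{m-1}\in\cF_1^\times\cF_2^\times$, contrary to \eqref{eq:power}. So we may compare coefficients of $t$ and divide by $pq$, obtaining
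\begin{equation}\label{eq:surface}
\sum_ic_i\psi_i=R_1+R_2,\qquad\psi_i=\frac{(g_i)_x}p-\frac{(g_i)_y}q.
\end{equation}
Here $R_j\in\cF_j$, and the $c_i\in\cF_1\cap\cF_2$ are not all zero. Divide by a nonzero $c_i$ of largest degree and renumber. We may then assume that $c_1=1$ and that $\deg c_i\le0$ whenever $c_i\ne0$.

\medskip\noindent\textbf{Blowing up $z_1$.}
Replace $g_i$ by $g_i+\delta_i(x(z_1))\,p+\delta_i(y(z_1))\,q$. This changes $\psi_i$ by a constant linear combination of $\phi_x$ and $\phi_y$, so \eqref{eq:surface} keeps its form. By \eqref{eq:chain}, the Taylor coefficients of the new $g_i$ at $z_1$ are obtained by applying $\delta_i$ to those of $f$. In particular $dg_i(z_1)=0$.

Translate the coordinates so that $z_1=(0,0)$. Let $f_{11},f_{12},f_{22}$ be the entries of the Hessian there, and put $\lambda=\lambda(z_1)$. Substitute $y=wx$. Then $p=x\tilde p$ and $q=x\tilde q$, where
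\[
\tilde p=f_{11}+f_{12}w+O(x),\qquad\tilde q=f_{12}+f_{22}w+O(x).
\]
Define $u$ and $v$ by
\[
\frac1u=x\phi_x=\frac{p_x}{\tilde p}-\frac{q_x}{\tilde q},\qquad
\frac1v=-y\phi_y=-w\Bigl(\frac{p_y}{\tilde p}-\frac{q_y}{\tilde q}\Bigr).
\]
These formulas show that $u=v$ on the line $x=0$.

Let $P_1$ and $P_2$ be the points of this line where $w$ equals $w_1=-f_{11}/f_{12}$ and $w_2=-f_{12}/f_{22}$. Note that $w_2/w_1=\lambda$. Near $P_1$ both $u$ and $v$ are unit multiples of $\tilde p$, and near $P_2$ both are unit multiples of $\tilde q$. So $(x,u)$ and $(y,v)$ are both local coordinate systems centred at $P_j$. Let $\Theta_j$ be the transition map $(x,u)\mapsto(y,v)$ at $P_j$. The germ $\Theta=\Theta_1^{-1}\circ\Theta_2$ has the form
\[
\Theta(x,u)=\bigl(x\,\rho(x,u),\ u\,\sigma(x,u)\bigr),\qquad\rho(0,0)=\lambda,\quad\sigma(0,u)=1,
\]
with $\rho,\sigma$ holomorphic.

For $h\in L$, let $h^{(j)}(x,u)$ be its meromorphic germ at $P_j$. An element of $\cF_1$ is a rational function of $\phi_x=1/(xu)$ with coefficients meromorphic in $x$, so it is the same function of $(x,u)$ at both points. Similarly, an element of $\cF_2$ is the same function of $(y,v)$ at both points. Thus
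\begin{equation}\label{eq:germs}
h^{(2)}=h^{(1)}\quad(h\in\cF_1),\qquad h^{(2)}=h^{(1)}\circ\Theta\quad(h\in\cF_2).
\end{equation}

In particular each nonzero $c_i$ defines a single $\Theta$-invariant germ. We claim that it is holomorphic. The map $\Theta$ permutes the finitely many branches of its zeros and poles. On a branch other than an axis, let $x$ and $u$ vanish to orders $a,b\ge1$. Then $x^b/u^a$ has a finite nonzero limit along the branch. Applying $\Theta$ preserves $a$ and $b$ and multiplies this limit by $\lambda^b$. Since $\lambda$ is not a root of unity, the branch would have an infinite orbit. Hence $c_i$ is $x^mu^l$ times a unit. Invariance gives $\lambda^m=1$, so $m=0$. Finally $l=-\deg c_i\ge0$, which proves the claim.

Subtracting the two germs of \eqref{eq:surface} and using \eqref{eq:germs}, we get
\begin{equation}\label{eq:cocycle}
\sum_ic_i\bigl(\psi_i^{(2)}-\psi_i^{(1)}\bigr)=R\circ\Theta-R,\qquad R=R_2^{(1)}.
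\end{equation}
The left side has no pole along $x=0$, since on that line
\[
\psi_i=\frac{\delta_if_{11}+w\,\delta_if_{12}}{f_{11}+wf_{12}}-\frac{\delta_if_{12}+w\,\delta_if_{22}}{f_{12}+wf_{22}}.
\]
If $R$ had order $m<0$ along $x=0$, the leading term in \eqref{eq:cocycle} would give $\rho(0,u)^m=1$, which is false. So $R$ has no pole along that line. As $\Theta$ fixes the line pointwise, the right side of \eqref{eq:cocycle} vanishes on it.

Now restrict \eqref{eq:cocycle} to $x=0$, multiply by $u$, and let $u\to0$. We have
\[
(u\psi_i)(P_1)=\frac{\delta_if_{11}}{f_{11}}-\frac{\delta_if_{12}}{f_{12}},\qquad
(u\psi_i)(P_2)=\frac{\delta_if_{12}}{f_{12}}-\frac{\delta_if_{22}}{f_{22}}.
\]
The second value minus the first is $\delta_i\lambda/\lambda$. Hence
\[
0=\sum_ic_i(0,0)\,\frac{\delta_i\lambda}\lambda=\frac1\lambda.
\]
This contradiction proves (B).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:count}

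Keep the notation of Section~\ref{sec:crit}, and let $X^\circ$ be given by Theorem~\ref{thm:lift}. Since $\dim(X\setminus X^\circ)\le2$, there is an algebraic set $\Sigma\subset Z_1\times Z_1$ of dimension at most $1$ such that only $O(1)$ points of $X\setminus X^\circ$ lie over each $(a,a')\notin\Sigma$.

Let $s=|S|\ge1$. Discard the pairs $(a,b)\in A\times B$ for which $a$ or $b$ was deleted from its curve, or $\{a\}\times Z_1\subset\Sigma$, or $pq=0$. These pairs lie on a fixed curve, so there are $O(n)$ of them. Let $T$ be the number of remaining pairs with $f(a,b)\in S$, and call these pairs \emph{marked}. It suffices to bound $T$.

Each real level set $\{f=c,\ pq\ne0\}$ in $Y$ is a one-dimensional manifold on which $dx$ and $dy$ do not vanish. These sets form a semialgebraic family. So each is a union of at most $C_1=O(1)$ arcs, along which $x$ and $y$ are strictly monotone. Number $A$ in order of increasing $x$, and $B$ in order of increasing $y$, breaking ties arbitrarily. Both indices are then strictly monotone along the marked points of an arc.

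Let $w$ be a large integer constant. If $T\le2wC_1s$, then $T^2\lesssim n^2s$ because $T\le n^2$, and we are done. Otherwise consider the pairs $(z,z')$ of marked points such that $z'$ is one of the next $w$ marked points after $z$ on its arc. There are at least $w(T-wC_1s)\ge wT/2$ such pairs. All of them lie on $X$: moving $z'$ back to $z$ along the arc joins $(z,z')$ to the diagonal through smooth points of $\{f(z)=f(z')\}$.

For $z=(a,b)$ and $z'=(a',b')$, define the \emph{gap} to be the absolute index difference of $a,a'$ plus that of $b,b'$. By monotonicity, the gaps on one arc sum to at most $2w^2n$. Hence at least $wT/4$ of our pairs have gap at most $h=8wC_1sn/T$. On these pairs, $(a,a')$ and $(b,b')$ each take at most $r=2nh$ values. We count them in three classes.
\begin{itemize}
\item At most $C_2T$ have $(a,a')\in\Sigma$, where $C_2$ does not depend on $w$. Indeed, given $(a,b)$ there are $O(1)$ choices of $a'$. There are then $O(1)$ choices of $b'$, since $f(a',\cdot)$ is not constant.
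\item Of the others, $O(r)$ lie outside $X^\circ$.
\item By Theorem~\ref{thm:lift} and Proposition~\ref{prop:AB}, $O(r^{(\tau+3)/(\tau+2)})$ lie in $X^\circ$.
\end{itemize}
Taking $w\ge8C_2$, we obtain
\[
T\lesssim(n^2s/T)^{\frac{\tau+3}{\tau+2}},\qquad\text{that is,}\qquad T^{2\tau+5}\lesssim(n^2s)^{\tau+3}.
\]
This is the first assertion. The second follows by taking $S=f(A,B)$. \qed

\section{Generic polynomials and curves}

It remains to bound $\tau(f)$ from below. We use the following principle.

Suppose that for some complex coefficient vector there are $\tau$ critical points with $\lambda\ne0,1$. They are nondegenerate, so they vary holomorphically with the coefficients. Suppose also that their invariants define a submersion from the coefficient space to $\C^\tau$ at this vector. By Baire's theorem, there is a nearby vector whose entries are algebraically independent and whose $\tau$ invariants are algebraically independent. An automorphism of $\C$ carries it to any other vector with algebraically independent entries, and preserves $\tau(f)$. So $\tau(f)\ge\tau$ for every generic member of the family.

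The same automorphisms show that the constants depend only on $d$. They transport the deleted points, $X^\circ$, $\Sigma$ and the conclusion of Theorem~\ref{thm:lift} from one generic member to any other. The remaining constant $C_1$ is bounded in terms of the degrees and the number of deleted points.

\begin{proof}[Proof of Theorem \ref{thm:poly}]
Let $P$ be a univariate polynomial of degree $d$ with distinct critical points $t_0,\dots,t_{d-2}$. Consider
\[
f=P(x)+P(y)+\varepsilon g(x,y),\qquad\deg g\le d.
\]
For small $\varepsilon$ there is a critical point near each $(t_i,t_l)$. Its invariant divided by $\varepsilon^2$ is holomorphic in $(\varepsilon,g)$, and at $\varepsilon=0$ it equals
\[
\frac{g_{xy}(t_i,t_l)^2}{P''(t_i)P''(t_l)}.
\]
Here $g_{xy}$ is an arbitrary polynomial of degree at most $d-2$. By Newton interpolation, its values at the $\binom d2$ points with $i+l\le d-2$ can be prescribed freely. So the corresponding invariants define a submersion at $g=xy$, for small $\varepsilon\ne0$. Apply Theorem~\ref{thm:main} with $\tau=\binom d2$.
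\end{proof}

For curves we need one more fact. In the rest of this section primes denote derivatives.

\begin{lemma}\label{lem:res}
At a polynomial $k$ of degree $r\ge1$ with simple roots $t_1,\dots,t_r$, the locally defined map $k\mapsto(k'(t_1),\dots,k'(t_r))$ on polynomials of degree at most $r$ has rank at least $\max(r-1,1)$.
\end{lemma}

\begin{proof}
The case $r=1$ is clear, so let $r\ge2$. The numbers $1/k'(t_j)$ are the residues of $1/k$. If $\dot k$ is in the kernel of the differential, then $\dot k/k^2$ has no residues. Hence $\dot k/k^2=(\chi/k)'$ for a polynomial $\chi$ of degree less than $r$. At infinity $\dot k/k^2=O(t^{-r})$, so $\chi/k=O(t^{1-r})$ and $\deg\chi\le1$. Thus the kernel has dimension at most $2$, and the rank is at least $r-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curves}]
A generic curve is smooth and irreducible over $\C$. We show that the squared distance $f$ has $\tau(f)\ge\binom{d-1}2+1$. Theorem~\ref{thm:main} then gives the stated exponent.

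Use coordinates $(u,v)$ in the plane. Let $P(v)$ have degree $d$ and distinct roots $v_0,\dots,v_{d-2},v_*$. Consider the curve $P(v)=\varepsilon g(u,v)$, where $\deg g\le d$. For bounded $u$ and small $\varepsilon$ it has branches
\[
v=v_l+\varepsilon g_l(u)+O(\varepsilon^2),\qquad g_l(u)=g(u,v_l)/P'(v_l),\qquad l\in\{0,\dots,d-2,*\}.
\]
Take the point with $u=x$ on branch $l\ne*$ and the point with $u=y$ on branch $*$. With $\ell=v_l-v_*$, their squared distance satisfies
\[
\tfrac12f=\tfrac12(x-y)^2+\tfrac12\ell^2+\varepsilon\ell\bigl(g_l(x)-g_*(y)\bigr)+O(\varepsilon^2).
\]
All error terms are holomorphic in the variables and in the coefficients of $g$.

Put $h_l=\ell\,(g_l-g_*)'$. Apply the implicit function theorem to the equations $f_x=0$ and $(f_x+f_y)/\varepsilon=0$. Each simple root $t$ of $h_l$ gives a critical point near $x=y=t$, and its invariant is
\[
\lambda=1-\varepsilon h_l'(t)+O(\varepsilon^2).
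\]
So it suffices to find $\binom{d-1}2+1$ of the numbers $h_l'(t)$ that define a submersion as functions of $g$.

Consider the functionals
\[
\Lambda_l(\psi)=(v_l-v_*)\Bigl(\frac{\psi(v_l)}{P'(v_l)}-\frac{\psi(v_*)}{P'(v_*)}\Bigr),\qquad0\le l\le d-2,
\]
on polynomials of degree at most $d-2$. They form a basis of the dual space. Indeed, a polynomial killed by all of them agrees with a multiple of $P'$ at $d$ points, and so is zero by degree. After renumbering $v_0,\dots,v_{d-2}$, all leading principal minors of the matrix $(\Lambda_l(v^i))$ are nonzero. Hence there are polynomials $\psi_i$ of degree at most $i$ with $\Lambda_i(\psi_i)=1$ and $\Lambda_l(\psi_i)=0$ for $l<i$. Take
\[
g(u,v)=\sum_{i=0}^{d-2}\psi_i(v)\int_0^uk_i(t)\,dt,\qquad\deg k_i\le d-1-i.
\]
Then $h_l=k_l+\sum_{i<l}\Lambda_l(\psi_i)k_i$. So the Jacobian matrix of the numbers $h_l'(t)$ with respect to $(k_0,\dots,k_{d-2})$ is block triangular.

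Fix polynomials $k_l^0$ of degree $d-1-l$ with simple roots, and evaluate at $k_l=\eta^{-l}k_l^0$. As $\eta\to0$ we have $\eta^lh_l\to k_l^0$. Use the roots of $h_l$ that tend to roots of $k_l^0$. The map in Lemma~\ref{lem:res} is homogeneous of degree one, so the $l$th diagonal block tends to its differential at $k_l^0$. For small $\eta$ the total rank is therefore at least
\[
\sum_{r=1}^{d-1}\max(r-1,1)=\binom{d-1}2+1.
\]

For two curves, let $v_0,\dots,v_{d-2}$ be roots of $P$ and let $v_*$ be a number that is not a root. Take the second curve to be a union of distinct horizontal lines, one of which is $v=v_*$. The same argument applies with $g_*=0$ and $\Lambda_l(\psi)=(v_l-v_*)\psi(v_l)/P'(v_l)$.
\end{proof}

\section{Proof of Theorem \ref{thm:translates}}

Let $Z=\{P=0\}$, and let $P_1,P_2$ be the partial derivatives of $P$. Write $\mathbf x=(x,x')$ for a point and $\mathbf y=(y,y')$ for a translation vector. Put $z=\mathbf x-\mathbf y$ and $X=\{P(z)=0\}\subset\C^4$. Then \eqref{eq:form} holds with $p=-q=P_1(z)$ and $p'=-q'=-P_2(z)$. For each coefficient of $P$, choose a derivation that sends it to $1$ and kills the other coefficients. Then \eqref{eq:der} holds, and the functions $-G_i$ are the monomials in $z$ of degree at most $d$.

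Let $\theta=-P_2/P_1\in\C(Z)$. Condition (A) holds, with $K_1=\C(\theta)(\mathbf x)$ and $K_2=\C(\theta)(\mathbf y)$. The projective closure of $Z$ is smooth and transverse to the line at infinity. So the conjugates $z_s$ of $z$ over $\C(\theta)$ are the $d(d-1)$ points of the transverse intersection $P=P_2+\theta P_1=0$. They are not collinear, since $d(d-1)>d$.

Suppose that $\gamma\in\C(Z)$ equals $R_1(\mathbf x)+R_2(\mathbf y)$, where $R_1,R_2$ are rational over $\C(\theta)$. Conjugating and subtracting gives
\[
R_1(\mathbf y+z_s)-R_1(\mathbf y+z_1)=\gamma(z_s)-\gamma(z_1).
\]
The gradient of $R_1$ is thus a rational map with two linearly independent periods, so it is constant. Hence $\gamma$ is an affine function of $z$ over $\C(\theta)$. If $\gamma=0$, the gradient is zero. This shows that $K_0=\C(\theta)$, and that $\C(Z)\cap(K_1+K_2)$ has dimension at most $3$ over $K_0$.

By Noether's $AF+BG$ theorem, the polynomials of degree at most $d$ that vanish at all the $z_s$ are spanned by $P$ and the multiples of $P_2+\theta P_1$ by polynomials of degree at most $1$. So the $G_i/p$ span a $K_0$-subspace of $\C(Z)$ of dimension $\binom{d+2}2-4$. Consequently some $\tau=\binom{d+2}2-7$ of the $G_i$ satisfy (B). By Theorem~\ref{thm:lift}, there are $O(n^{1+1/(\tau+2)})$ incidences in $X^\circ$, and $\tau+2=(d^2+3d-8)/2$.

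Finally, there is a fixed curve $\Sigma$ such that each point $\mathbf x\notin\Sigma$ takes part in $O(1)$ incidences outside $X^\circ$. All but $O(1)$ translates of $Z$ meet $\Sigma$ in $O(1)$ points. So there are only $O(n)$ incidences outside $X^\circ$. \qed

\end{document}
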